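\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\wt}{\widetilde}

\title{$S^1$-equivariant torsion and the length spectrum of Besse Finsler metrics on $\CP^m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Katok and Ziller constructed Finsler metrics on $\CP^m$ whose geodesics are all closed but do not all have the same length. We prove that these examples exhaust the possible length spectra. Every Finsler metric with all geodesics closed, on a simply connected manifold with the cohomology ring of $\CP^m$, $m\ge2$, has the same length spectrum as a Katok metric, with the same multiplicities. As an application, we determine the length spectrum of every Finsler geodesic flow on such a manifold which is contained in a compact torus, and we bound the dimension of the torus sharply.

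The proof uses the torsion in the integral $S^1$-equivariant homology of sublevel sets of the energy. At a multiple of the common period, we compute this torsion in terms of an explicit rational function. Its part at each large prime then determines the rational homology at a shorter length.
\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

A Finsler metric on a closed manifold is called \emph{Besse} if all of its geodesics are closed. For Riemannian metrics on simply connected manifolds, Berger conjectured that all prime geodesics then have the same length. For irreversible Finsler metrics this is false, by examples of Katok \cite{katok} and Ziller \cite{ziller}. The question which replaces Berger's conjecture is whether these examples account for all possible length spectra. This paper answers the question for complex projective spaces. The proof has three parts.

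\medskip
(1) \emph{Torsion.} For a large prime $p$, the $p$-torsion in the $S^1$-equivariant homology of the space of loops of length at most $k$ determines the rational equivariant homology of the space of loops of length at most $k/p$.

\medskip
(2) \emph{A rational function.} When $k$ is a suitable multiple of the common period, this torsion is encoded in one rational function of one variable. We show that the function is a constant divided by a product of linear factors, whose roots fill $m+1$ nested intervals of integers.

\medskip
(3) \emph{Comparison.} Letting $k$ and $p$ tend to infinity together, we obtain the homology at every length from the endpoints of the intervals. Since sublevel sets increase with the length, the endpoints must be those of a Katok metric.

\subsection{Finsler preliminaries}

Let $F$ be a Finsler metric on a closed manifold $M$. We assume that $F$ is smooth away from the zero section and strongly convex, but not that it is reversible. Let $Y$ be the unit tangent bundle. The geodesic flow $\phi_t$ is the Reeb flow of a contact form $\alpha$ on $Y$. Write
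\[
Y_t=\{v\in Y\mid \phi_t(v)=v\}.
\]
The \emph{length spectrum} is the set of $t>0$ with $Y_t\neq\emptyset$.

If $F$ is Besse, then the geodesics have a common period by Wadsley's theorem \cite{wadsley}, so the flow defines an action of $S^1$ on $Y$. In this case we define the \emph{multiplicity} of $t$ by
\[
\mu(t)=\dim H^*(Y_t/S^1;\Q).
\]
It is positive exactly when $t$ is in the length spectrum. If there are finitely many closed geodesics of length $t$, it is their number.

\begin{example}[Katok metrics \cite{katok,ziller}]
Scale the Fubini-Study metric on $\CP^m$ so that its prime geodesics have length $1$. Given $\xi=(\xi_0,\ldots,\xi_m)\in\R^{m+1}$, let $V_\xi$ generate the isometries $\operatorname{diag}(e^{2\pi i\xi_0t},\ldots,e^{2\pi i\xi_mt})$. Let $N$ be a real number such that the \emph{frequencies}
\begin{equation}\label{eqn:freq}
s_{ij}=N+\xi_i-\xi_j,\qquad 0\le i,j\le m,\quad i\ne j,
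\end{equation}
are positive. Then $\eta\mapsto N|\eta|+\eta(V_\xi)$ is the dual norm of a Finsler metric $F_{N,\xi}$. The oriented equators of the coordinate lines are closed geodesics of lengths $1/s_{ij}$, and the length spectrum consists of the multiples of these numbers.

If all $s_{ij}$ are integers, then $F_{N,\xi}$ is Besse. The equators are the only geodesics invariant under the diagonal torus, so the Euler characteristic of $Y_t/S^1$ is the number of pairs $i\neq j$ with $s_{ij}t\in\Z$.
\end{example}

\subsection{The length spectrum}

We say that a closed manifold $M$ is a \emph{cohomology $\CP^m$} if it is simply connected and $H^*(M;\Z)=\Z[x]/(x^{m+1})$ with $\deg x=2$.

\begin{theorem}\label{thm:main}
Let $M$ be a cohomology $\CP^m$ with $m\ge2$. Let $F$ be a Besse Finsler metric on $M$, scaled so that $\phi_1$ is the identity. Then there exist $N$ and $\xi$ such that the numbers \eqref{eqn:freq} are positive integers and the following holds. For every $t>0$, the space $Y_t/S^1$ has no rational cohomology in odd degrees, and
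\[
\mu(t)=\#\{(i,j)\mid i\neq j,\ s_{ij}t\in\Z\}.
\]
In particular, $F$ has the same length spectrum as the Katok metric $F_{N,\xi}$, with the same multiplicities.
\end{theorem}

Thus the spectrum is generated by $m(m+1)$ frequencies which depend on only $m+1$ parameters. For example, on $\CP^2$ the six frequencies always have the form $N\pm a$, $N\pm b$, $N\pm(a+b)$. By contrast, ellipsoids show that the frequencies of a periodic Reeb flow on the standard contact sphere satisfy no relations.

\begin{remark}
We do not prove that the geodesic flow is conjugate to that of $F_{N,\xi}$. The proof uses $\pi_2(M)=\Z$ in an essential way, and it does not apply to spheres or to the other projective spaces.
\end{remark}

\subsection{Torus actions}

Theorem~\ref{thm:main} also constrains flows which are not periodic.

\begin{theorem}\label{thm:torus}
Let $F$ be any Finsler metric on a cohomology $\CP^m$ with $m\ge2$. Suppose that the geodesic flow is contained in a compact torus $T$ which acts effectively on $Y$ and preserves $\alpha$. Then:
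\begin{description}
\item{(a)} $\dim T\le m+1$.
\item{(b)} The length spectrum of $F$ is that of a Katok metric $F_{N,\xi}$.
\end{description}
\end{theorem}

The bound in (a) is attained by the Katok metrics. For the Fubini-Study metric, $Y$ is a prequantization bundle over the manifold of flags $L\subset H\subset\mathbb C^{m+1}$, where $L$ is a line and $H$ is a hyperplane. A Hamiltonian torus action on the base lifts to $Y$ after passing to a finite cover of the torus. So we obtain:

\begin{corollary}
For $m\ge2$, a torus with an effective Hamiltonian action on this flag manifold, equipped with its invariant monotone symplectic form, has dimension at most $m$.
\end{corollary}

\subsection{Relation with other approaches}

The starting point is an idea of Hutchings-Nelson \cite{hn}. They lift cylindrical contact homology to an $S^1$-equivariant Morse-Bott theory over $\Z$. In this theory a good Reeb orbit of multiplicity $d$ contributes a copy of $\Z/d$ in infinitely many degrees, in addition to the generator seen over $\Q$. So the torsion remembers covering multiplicities. We use this torsion to recover short geodesics from their long iterates. For geodesic flows, the Borel construction can be applied directly to the loop space, and no holomorphic curves are needed.

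In the Riemannian case, Berger's conjecture was proved for $S^2$ by Gromoll-Grove \cite{gg} and for spheres of dimension at least four by Radeschi-Wilking \cite{rw}. A recent preprint of Dittmer \cite{dittmer} treats dimension three. Radeschi-Wilking also prove the Riemannian analogue of Proposition~\ref{prop:perfect} below, by a different method. For Finsler metrics on $S^2$, the periods can be studied using Seifert fibrations; see \cite{fls,lange}. Mazzucchelli-Radeschi \cite{mr} use equivariant torsion to show that convex contact spheres with periodic flow resemble ellipsoids. We do not know of an earlier classification of Besse Finsler length spectra on $\CP^m$ for any $m\ge2$.

Several ingredients are borrowed. The first step of Proposition~\ref{prop:period} is the classical argument of Bott and Samelson; see \cite[Ch.\ 7]{besse}. Twisting the coefficients by $\pi_2(M)$ in order to kill the homology of the loop space is due to Ritter \cite{ritter}. The use of an iterated Smith inequality in Proposition~\ref{prop:even} follows \c{C}ineli-Ginzburg-G\"urel \cite{cgg}, and localization at a prime is familiar in Floer theory from \cite{shz}. Rational functions like \eqref{eqn:R} appear in Givental's heuristic description of equivariant Floer theory \cite{givental} and in Mahler's Pad\'e approximations to powers of the logarithm \cite{mahler}. The interlacing of endpoints in \S\ref{sec:proof} resembles the formula for hypergeometric Hodge numbers in \cite{cg}.

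\subsection{The plan}

In \S\ref{sec:morse} we set up the Morse theory and compute the homology of sublevel sets at multiples of the period. In \S\ref{sec:lattices} we relate equivariant torsion to rational homology at shorter lengths. In \S\ref{sec:rational} we compute the torsion. Theorem~\ref{thm:main} is proved in \S\ref{sec:proof}, and Theorem~\ref{thm:torus} in \S\ref{sec:torus}.

\paragraph{Notation conventions.} In \S\ref{sec:morse}--\S\ref{sec:proof}, $M$ and $F$ are as in Theorem~\ref{thm:main}, and $n=2m\ge4$. Note that $Y$ is simply connected. Equivariant homology means Borel homology, and $u$ is the generator of $H^2(BS^1;\Z)$. We write $\K=\Q(q)$. For a prime $p$, we let $A_p\subset\K$ be the localization of $\Z[q]$ at the ideal $(p)$. This is a discrete valuation ring with valuation $v_p$ and residue field $\F_p(q)$, in which $q$ and $1-q$ are units.

\section{Morse-Bott theory on the loop space}\label{sec:morse}

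\subsection{Critical manifolds}

Let $\Lambda$ be the space of $H^1$ loops $\R/\Z\to M$, and let
\[
\Lambda^t=\Big\{\gamma\in\Lambda\ \Big|\ \int_0^1F(\gamma')^2\le t^2\Big\}.
\]
We identify $\Lambda^0$ with $M$. Call $t>0$ \emph{regular} if $Y_t=\emptyset$. The other values form a discrete set of rational numbers. If $t$ is not regular, then $t_-$ and $t_+$ denote regular values just below and just above $t$.

The Finsler energy is not $C^2$. As usual, one does Morse theory on spaces of broken geodesics, where the energy is $C^1$ and is smooth near the nonconstant critical points; see \cite{shen}. Since the flow is a circle action, each component $C$ of $Y_t$ is a nondegenerate critical manifold. It has an $S^1$-equivariant negative bundle $\nu_C$, and there is an equivariant map
\begin{equation}\label{eqn:thom}
\coprod_C(D\nu_C,S\nu_C)\longrightarrow(\Lambda^{t_+},\Lambda^{t_-}).
\end{equation}
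This induces an isomorphism on homology with any local coefficients, and hence also on equivariant homology.

\begin{lemma}\label{lem:parity}
Every such $C$ has odd dimension and odd Morse index.
\end{lemma}

\begin{proof}
The flow preserves a Hermitian structure on $\ker\alpha$ compatible with $d\alpha$. So in a unitary trivialization along a closed orbit, the linearized flow is a path in $U(n-1)$. The fixed space of its endpoint is complex, so $C$ has odd dimension.

On an orientable manifold, the Morse index of a closed geodesic equals the lower semicontinuous Conley-Zehnder index of the linearized flow on $\ker\alpha$, in a suitable trivialization \cite{liu,long}. The parity does not depend on the trivialization. For a unitary path whose eigenvalues turn through angles $2\pi\theta_1,\ldots,2\pi\theta_{n-1}$, this index is $\sum_j(2\lceil\theta_j\rceil-1)$, which is odd.
\end{proof}

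In the Riemannian case the parity of the index is due to Wilking \cite{wilking}.

\subsection{The universal cover}

We have $\pi_1(\Lambda)=\pi_2(M)=\Z$. Let $\wt\Lambda$ be the universal cover, and let $q$ generate the deck group. For $X\subset\Lambda$, let $\wt X$ be its inverse image. Then $\wt M=\coprod_{j\in\Z}M_j$ with $qM_j=M_{j+1}$. The circle action lifts to $\wt\Lambda$, commutes with $q$, and fixes $\wt M$ pointwise.

If $A$ is a $\Z[q^{\pm1}]$-algebra, then $H_*(X;A)$ and $H^*(X;A)$ denote the homology of $C_*(\wt X)\otimes_{\Z[q^{\pm1}]}A$ and of $\operatorname{Hom}_{\Z[q^{\pm1}]}(C_*(\wt X),A)$. The equivariant versions are defined likewise. When we write $H_*(\wt X)$, the coefficients are in $\Z$. We also denote by $x$ the pullback of $x$ under evaluation at $0$.

Let $\Omega\subset\Lambda$ be the space of loops based at a point. The circle bundle over $M$ with Euler class $x$ is a homotopy sphere, so $\wt\Omega\simeq\Omega S^{n+1}$. Thus $H_*(\wt\Omega)$ is $\Z$ in each degree divisible by $n$ and zero otherwise, and $H^*(\wt\Omega)$ is a divided power algebra. The deck group acts trivially on these because $\Omega$ is an H-space.

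\begin{lemma}\label{lem:classes}
After possibly replacing $q$ by $q^{-1}$, there are classes $\wt x\in H^2_{S^1}(\wt\Lambda)$ and $z\in H^n_{S^1}(\wt\Lambda)$ such that $\wt x$ lifts $x$, and
\[
\wt x|_{M_j}=x+ju,\qquad \wt x^{m+1}=uz.
\]
\end{lemma}

\begin{proof}
Since $H^1_{S^1}(\wt\Lambda)=0$, the Gysin sequence shows that $x$ has a lift $\wt x$. We normalize it by $\wt x|_{M_0}=x$. A path from $M_j$ to $M_{j+1}$ sweeps out an equivariant map $S^2\to\wt\Lambda$ on which $x$ has degree $\pm1$. The restrictions of $\wt x$ to the two poles therefore differ by $\pm u$, with a sign independent of $j$. Finally $x^{m+1}=0$, so the Gysin sequence shows that $\wt x^{m+1}$ is divisible by $u$.
\end{proof}

\subsection{Localization}

Let $p$ be a prime and $X=\Lambda^t$ with $t$ regular. Taking $p$-fold iterates gives a homeomorphism
\begin{equation}\label{eqn:iterate}
\Lambda^{t/p}\simeq X^{\Z/p}.
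\end{equation}
Under this identification, the circle acts on $\Lambda^{t/p}$ through its $p^{th}$ power. The map on $\pi_1(\Lambda)$ is multiplication by $p$, so the monodromy $q$ is replaced by $q^p$.

\begin{lemma}\label{lem:loc}
The following groups vanish for $j$ sufficiently large:
\[
H_j^{S^1}(X,M;A)\ \text{ if }\Q\subset A,\qquad
H_j^{S^1}(X,X^{\Z/p};A_p),\qquad
H_j^{\Z/p}(X,X^{\Z/p};\F_p(q)).
\]
\end{lemma}

\begin{proof}
By \eqref{eqn:iterate}, the $\Z/p$-fixed part of the map \eqref{eqn:thom} is the corresponding map at level $t/p$. So, filtering by the energy, we may replace each pair by finitely many finite equivariant cell complexes. Every relative cell has a finite isotropy group whose order is invertible in the coefficients. Such a cell has equivariant homology in only one degree.
\end{proof}

\subsection{Multiples of the period}

Let $\lambda$ be the number of conjugate points in $(0,1]$ along a unit speed geodesic, counted with multiplicity. The conjugate point at time $1$ always has multiplicity $n-1$, so $\lambda$ is locally constant on $Y$, and hence constant. Put $N=\lambda/n$.

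Fix an irrational $\epsilon>0$ which is smaller than the length of every nonconstant geodesic loop. From now on, $k$ denotes a positive multiple of $n$, and we write
\[
X_k=\Lambda^{k+\epsilon},\qquad r=kN\in\Z.
\]

\begin{proposition}\label{prop:period}
The homology $H_*(\wt X_k)$ is concentrated in even degrees at most $nr+n$. Its top group is a free $\Z[q^{\pm1}]$-module on one generator $\Theta$. Moreover:
\begin{description}
\item{(a)} The classes $x^i\cap\Theta$ for $0\le i\le m$ are a basis of a free $\Z[q^{\pm1}]$-submodule. The quotient is a free abelian group of rank $(m+1)r$ which is annihilated by a power of $1-q$.
\item{(b)} The image of $x^m\cap\Theta$ in $H_{nr}(\wt\Lambda)$ is the image of a generator of $H_{nr}(\wt\Omega)$.
\end{description}
\end{proposition}

\begin{proof}
\emph{Step 1.} Write $\Omega^t=\Omega\cap\Lambda^t$, for an arbitrary base point. We claim that
\begin{equation}\label{eqn:fiber}
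H_j(\wt\Omega^{k+\epsilon})=
\begin{cases}
H_j(\wt\Omega),& j\le nr-2,\\
\Z[q^{\pm1}],& j=nr,\\
0,&\text{otherwise.}
\end{cases}
\end{equation}
By periodicity and the choice of $\epsilon$, the only critical length in $[k-\epsilon,k+\epsilon]$ is $k$. Every geodesic has $k\lambda=nr$ conjugate points in $(0,k]$. By the Morse index theorem:
\begin{itemize}
\item Geodesic loops of length less than $k$ have index plus nullity at most $nr-n+1$.
\item Those of length $k$ form a nondegenerate critical sphere $S^{n-1}$ of index $nr-n+1$.
\item Those of length greater than $k$ have index at least $nr$.
\end{itemize}
Perturb the degenerate critical points as in \cite[\S22]{milnor}. By the third point, $\Omega$ is obtained from $\Omega^{k+\epsilon}$ by attaching cells of dimension at least $nr$, which gives the first line of \eqref{eqn:fiber}. By the first point, $\wt\Omega^{k-\epsilon}$ has no homology above degree $nr-n+1$. By the second point, the pair $(\wt\Omega^{k+\epsilon},\wt\Omega^{k-\epsilon})$ has homology $\Z[q^{\pm1}]$ in degrees $nr-n+1$ and $nr$, and no other homology. Since $n\ge4$, the remaining lines follow.

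\emph{Step 2.} Replace $X_k$ by the homotopy equivalent compact space of broken geodesics. The level $k+\epsilon$ is regular on every fiber of the evaluation map to $M$. So by Ehresmann's theorem, applied after a $C^1$-small smoothing of the energy, this map is a fiber bundle with fiber homotopy equivalent to $\Omega^{k+\epsilon}$.

The Serre spectral sequence of $\wt X_k\to M$ has $E^2=H_*(M)\otimes H_*(\wt\Omega^{k+\epsilon})$. This lies in even degrees, so the spectral sequence degenerates. Cap product with $x$ acts on the first factor. The row of fiber degree $nr$ is a submodule of $H_*(\wt X_k)$, and it is freely generated by the classes $x^i\cap\Theta$. There are $r$ other nonzero rows. Each is a copy of $H_*(M)$ on which $q$ acts trivially. This proves everything except (b).

\emph{Step 3.} The spectral sequences for $\wt X_k$ and $\wt\Lambda$ give exact sequences
\begin{gather*}
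0\to H_{nr}(\wt\Omega^{k+\epsilon})\to H_{nr}(\wt X_k)\to H_{nr-n}(\wt\Omega^{k+\epsilon})\to0,\\
0\to H_{nr}(\wt\Omega)\to H_{nr}(\wt\Lambda)\to H_{nr-n}(\wt\Omega)\to0,
\end{gather*}
and inclusion maps the first to the second. The map on the right is an isomorphism by \eqref{eqn:fiber}. A closed geodesic of length greater than $k$ has index at least $nr$ as a based loop. By Lemma~\ref{lem:parity}, it has index at least $nr+1$ as a free loop. So the middle map is surjective, and therefore the left map is surjective. Since $x^m\cap\Theta$ generates $H_{nr}(\wt\Omega^{k+\epsilon})$ over $\Z[q^{\pm1}]$, part (b) follows.
\end{proof}

\section{Equivariant homology of sublevel sets}\label{sec:lattices}

\subsection{Perfectness}

\begin{proposition}\label{prop:even}
For every regular $t$ and every prime $p$, the $A_p$-module $H_*(\Lambda^t;A_p)$ is free of rank $m+1$ and is concentrated in even degrees.
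\end{proposition}

\begin{proof}
Let $h(t)=\dim H_*(\Lambda^t;\F_p(q))$. For $X=\Lambda^t$ and $j$ large, the dimension of $H_j^{\Z/p}(X;\F_p(q))$ is at most $h(t)$, by the spectral sequence of the Borel construction. By Lemma~\ref{lem:loc}, it equals $\dim H_*(X^{\Z/p};\F_p(q))$. This is $h(t/p)$, because replacing $q$ by $q^p$ only extends the coefficient field. Thus $h(t/p)\le h(t)$.

By Proposition~\ref{prop:period}(a), we have $h(k+\epsilon)=m+1$. Choose $i$ and $k$ so that $(k+\epsilon)/p^i$ lies in the same interval of regular values as $t$. Applying the above inequality $i$ times gives $h(t)\le m+1$.

The critical manifolds are closed and odd dimensional, so the Euler characteristic of $H_*(\Lambda^t;\F_p(q))$ is $\chi(M)=m+1$. Hence this homology has dimension $m+1$ and lies in even degrees. The proposition follows from the universal coefficient theorem.
\end{proof}

Let $A$ be $A_p$ or $\K$. By Leray-Hirsch, $H^*_{S^1}(\Lambda^t;A)$ is a free $A[u]$-module of rank $m+1$, concentrated in even degrees. By Lemma~\ref{lem:loc}, the restriction map
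\begin{equation}\label{eqn:res}
H^*_{S^1}(\Lambda^t;A)\longrightarrow H^*(M;A)[u]
\end{equation}
becomes an isomorphism after extending scalars to $\K[u^{\pm1}]$. In particular it is injective. Define
\[
E(t)=\sum_{0<s<t}\mu(s).
\]

\begin{proposition}\label{prop:perfect}
\begin{description}
\item{(a)} For every $t>0$, the cohomology $H^*(Y_t/S^1;\Q)$ lies in even degrees.
\item{(b)} For regular $t$ and $A=\K$, the cokernel of \eqref{eqn:res} has dimension $E(t)$.
\item{(c)} If $t$ is a positive integer, then $\mu(t)=m(m+1)$.
\end{description}
\end{proposition}

\begin{proof}
Let $C$ be a component of $Y_t$. Some iterate of $C$ lies in the simply connected critical manifold $Y$, and $H^1(C;\Z)$ is torsion-free. So the cover $\wt\Lambda$ is trivial over $C$.

Since \eqref{eqn:res} is injective, so is the restriction from $\Lambda^{t_+}$ to $\Lambda^{t_-}$. Hence $H^*_{S^1}(\Lambda^{t_+},\Lambda^{t_-};A)$ lies in odd degrees. Let $o$ be the orientation local system of $\nu_C$. By \eqref{eqn:thom} and Lemma~\ref{lem:parity}, $H^*_{S^1}(C;o\otimes A)$ lies in even degrees.

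If $o$ were nontrivial, then the Bockstein of the unit in $H^0_{S^1}(C;\F_2(q))$ would be a nonzero element of $H^1_{S^1}(C;o\otimes A_2)$. So $o$ is trivial. Taking $A=\K$ now proves (a). It also shows that the cokernel of \eqref{eqn:res} grows by $\mu(t)$ dimensions as the level crosses $t$, which proves (b).

For (c), the Euler class of $Y\to M$ is $\pm(m+1)x^m$. So $H^*(Y;\Q)$ has one generator in each of the degrees $0,2,\ldots,2m-2$ and $2m+1,2m+3,\ldots,4m-1$. Let $P(w)=\sum_iw^i\dim H^{2i}(Y/S^1;\Q)$. By (a) and the Gysin sequence,
\[
(1-w)P(w)=(1-w^{m+1})(1+w+\cdots+w^{m-1}).
\]
Thus $P(1)=m(m+1)$.
\end{proof}

\subsection{Lattices}

Let $V=H_*(M;\K)$, and let $e_0,\ldots,e_m$ be the basis dual to $1,x,\ldots,x^m$. Grade $V[u^{\pm1}]$ so that $u$ has degree $-2$. A \emph{lattice} is a finitely generated graded $\K[u]$-submodule of $V[u^{\pm1}]$ of rank $m+1$. For regular $t$, define the lattice
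\[
\cL(t)=\{v\in V[u^{\pm1}]\mid \langle\beta|_M,v\rangle\in\K[u]\text{ for all }\beta\in H^*_{S^1}(\Lambda^t;\K)\}.
\]
We have
\begin{equation}\label{eqn:monotone}
V[u]\subset\cL(t)\subset\cL(t')\quad\text{for }t<t',\qquad\qquad \dim_\K\cL(t)/V[u]=E(t).
\end{equation}

Given a lattice $\cL$ and a prime $p$, choose a homogeneous basis of $\cL$ and substitute
\[
q\mapsto q^p,\qquad u\mapsto p.
\]
Let $\cL[p]\subset V$ be the $A_p$-span of the resulting vectors. A nonzero element of $\K$ is a unit of $A_p$ for all but finitely many $p$, and the substitution preserves units. So any finite homogeneous generating set of $\cL$ gives the same $\cL[p]$, for all but finitely many $p$.

\begin{lemma}\label{lem:special}
If $\cL[p]=\cL'[p]$ for infinitely many $p$, then $\cL=\cL'$.
\end{lemma}

\begin{proof}
The nonzero entries of the transition matrix between homogeneous bases have the form $cu^e$ with $c\in\K$. For large $p$, such an entry specializes to an element of valuation $e$. So all of the exponents $e$ are nonnegative. The same holds for the inverse matrix.
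\end{proof}

\subsection{Torsion}

Suppose that $H_*(X;A)$ is concentrated in finitely many even degrees. By the Gysin sequence, $u:H^{S^1}_{2j+2}(X;A)\to H^{S^1}_{2j}(X;A)$ is surjective with kernel $H_{2j+2}(X;A)$. So for large $j$ these groups are identified with each other, and we denote them by
\[
\cT(X;A)=H^{S^1}_{2j}(X;A),\qquad j\gg0.
\]
The kernels of the powers of $u$ filter $\cT(X;A)$, with graded pieces $H_{2i}(X;A)$.

Pairing with the classes $x^lu^{j-l}$ identifies $\cT(M;\K)$ with $V$. Under this identification, $\cT(M;A_p)$ is the $A_p$-span $V_p$ of $e_0,\ldots,e_m$. For regular $s$, Lemma~\ref{lem:loc} and Proposition~\ref{prop:even} give
\[
V_p\subset\cT(\Lambda^s;A_p)\subset\cT(\Lambda^s;\K)=V.
\]
The quotient $\cT(\Lambda^s;A_p)/V_p$ is the torsion group $H^{S^1}_{2j}(\Lambda^s,M;A_p)$ for $j\gg0$.

\begin{proposition}\label{prop:torsion}
Fix a regular $t$, and let $p$ be sufficiently large depending on $t$. If $s$ is regular and $s/p$ lies in the same interval of regular values as $t$, then
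\[
\cT(\Lambda^s;A_p)=\cL(t)[p].
\]
In particular, the $A_p$-module $\cT(\Lambda^s;A_p)/V_p$ has length $E(t)$.
\end{proposition}

\begin{proof}
After inverting one nonzero element of $\Z[q^{\pm1}]$, the homology of $\Lambda^t$ becomes free and even. Over this ring, choose homogeneous equivariant cohomology classes $\beta_0,\ldots,\beta_m$ which restrict to a basis of the ordinary cohomology of $\Lambda^t$. For large $p$, they have the same property over $A_p$. The lattice $\cL(t)$ is spanned by the basis dual to the classes $\beta_i|_M$.

By \eqref{eqn:iterate}, the Borel construction of $(\Lambda^s)^{\Z/p}$ is the pullback of that of $\Lambda^t$ by the self-map of $BS^1$ of degree $p$. By Leray-Hirsch, the pullbacks of the $\beta_i$ are a basis of $H^*_{S^1}((\Lambda^s)^{\Z/p};A_p)$ over $A_p[u]$. Their restrictions to $M$ are obtained from the classes $\beta_i|_M$ by the substitution $q\mapsto q^p$, $u\mapsto pu$. Passing to the dual in a large degree, we get $\cT((\Lambda^s)^{\Z/p};A_p)=\cL(t)[p]$. By Lemma~\ref{lem:loc}, this equals $\cT(\Lambda^s;A_p)$.

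By \eqref{eqn:monotone}, a homogeneous basis of $\cL(t)$ has determinant $cu^{-E(t)}$ with $c\in\K$ nonzero. This gives the length.
\end{proof}

\section{Computation at multiples of the period}\label{sec:rational}

\subsection{Rational functions}

Let $f(\sigma)$ be a rational function over $\Q$ whose poles are at integers and have order at most $m+1$. Write its polar part as $\sum_{j,l}c_{j,l}(\sigma-j)^{-l-1}$, and define
\begin{equation}\label{eqn:bracket}
[f]=\sum_{j\in\Z}\sum_{l=0}^m c_{j,l}\,q^je_l.
\end{equation}
The map $f\mapsto[f]$ identifies the functions of this kind which vanish at infinity with
\[
\bigoplus_l\Q[q^{\pm1}]e_l=\cT(\wt M)\otimes\Q=\cT(\wt X_k)\otimes\Q,
\]
where the last equality holds by Lemma~\ref{lem:loc}.

Cap product with $\wt x$, followed by the inverse of $u$, is an endomorphism of $\cT(\wt X_k)$. It induces cap product with $x$ on the graded pieces. Since $\wt x|_{M_j}=x+ju$, it sends $[f]$ to $[\sigma f]$. Moreover, for $j$ large,
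\begin{equation}\label{eqn:residue}
\big\langle\wt x^eu^{j-e},[f]\big\rangle=\sum_{i\in\Z}\operatorname{Res}_{\sigma=i}\sigma^ef(\sigma).
\end{equation}

The top group of $H_*(\wt X_k)$ is the smallest nonzero step of the filtration of $\cT(\wt X_k)$. So $\Theta$ defines an element of $\cT(\wt X_k)$, which we write as $[R]$ for a rational function $R$ vanishing at infinity.

\subsection{The top class}

\begin{proposition}\label{prop:R}
There is an integer $c\neq0$, independent of $k$, with the following property. For each $k$ there are integers
\[
\alpha_0\le\cdots\le\alpha_m\le\beta_m\le\cdots\le\beta_0,\qquad \sum_{l=0}^m(\beta_l-\alpha_l)=(m+1)r,
\]
such that
\begin{equation}\label{eqn:R}
R=\pm\frac{c^r\,r!}{Q},\qquad Q(\sigma)=\prod_{l=0}^m\ \prod_{j=\alpha_l}^{\beta_l}(\sigma-j).
\end{equation}
For every prime $p$, the module $\cT(X_k;A_p)$ is the $A_p$-span of the vectors $[gR]$ with $g\in\Z[\sigma]$. If $p$ does not divide $c$, then the length of $\cT(X_k;A_p)/V_p$ is
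\begin{equation}\label{eqn:length}
\sum_{l,l'=0}^m v_p\big((\beta_{l'}-\alpha_l)!\big)-(m+1)\,v_p(r!).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} We determine the behavior of $R$ at infinity. Let $J=(m+1)r+m$. Given $e\le J$, write $e=(m+1)d+i$ with $0\le i\le m$. By Lemma~\ref{lem:classes}, $\wt x^e=u^d\wt x^iz^d$.

If $e<J$, then $\wt x^iz^d$ has degree less than $nr+n$. The class $[R]$ maps to zero in all such degrees, so the pairing \eqref{eqn:residue} vanishes for $f=R$.

If $e=J$, the pairing is $\langle z^r,x^m\cap\Theta\rangle$. Let $z|_{\wt\Omega}$ be $c$ times a generator. Since $H^*(\wt\Omega)$ is a divided power algebra, Proposition~\ref{prop:period}(b) shows that the pairing is $\pm c^rr!$. Thus
\begin{equation}\label{eqn:decay}
R=\pm c^rr!\,\sigma^{-J-1}+O(\sigma^{-J-2}).
\end{equation}

\emph{Step 2.} Let $W\in\Q[q^{\pm1}]$ be the determinant of $[R],[\sigma R],\ldots,[\sigma^mR]$ in the basis $e_0,\ldots,e_m$. These vectors project to the classes $x^i\cap\Theta$ in the graded pieces. By Proposition~\ref{prop:period}(a), their span over $\Q[q^{\pm1}]$ has codimension $(m+1)r$, and the quotient is annihilated by a power of $1-q$. Therefore
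\begin{equation}\label{eqn:W}
W=w\,q^a(1-q)^{(m+1)r}
\end{equation}
for some nonzero $w\in\Q$ and some $a\in\Z$. For the same reason, these $m+1$ vectors are a basis of $\cT(X_k;A_p)$. This module contains $[gR]$ for every $g\in\Z[\sigma]$, so it is spanned by all such vectors.

\emph{Step 3.} Since $W\neq0$, the function $R$ has a pole of order $m+1$. Let $\alpha_l$ and $\beta_l$ be the smallest and largest integers at which $R$ has a pole of order greater than $l$. The $e_l$ coordinate of $[gR]$ involves only the powers $q^j$ with $\alpha_l\le j\le\beta_l$. So the exponents in $W$ lie between $\sum\alpha_l$ and $\sum\beta_l$.

The coefficient of $q^{\sum\alpha_l}$ in $W$ is the determinant, on polynomials of degree at most $m$, of the functionals
\[
g\longmapsto\text{the coefficient of $(\sigma-\alpha_l)^{-l-1}$ in }gR.
\]
Suppose that $\alpha_l=v$ exactly for $l_0\le l\le l_1$, and put $n_v=l_1-l_0+1$. Then $R=(\sigma-v)^{-l_1-1}h_v(\sigma)$ with $h_v(v)\ne0$. The functionals for $l_0\le l\le l_1$ are the first $n_v$ Taylor coefficients of $gh_v$ at $v$. By the confluent Vandermonde formula, the determinant is
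\begin{equation}\label{eqn:vandermonde}
\pm\prod_vh_v(v)^{n_v}\prod_{v<v'}(v'-v)^{n_vn_{v'}}\neq0.
\end{equation}
By the same argument, the coefficient of $q^{\sum\beta_l}$ is nonzero. Comparing with \eqref{eqn:W} gives $\sum(\beta_l-\alpha_l)=(m+1)r$.

It follows that $Q$ has degree $J+1$. By the definition of $\alpha_l$ and $\beta_l$, the function $QR$ is a polynomial. By \eqref{eqn:decay}, it is the constant $\pm c^rr!$. Since $R\ne0$, we have $c\ne0$. This proves \eqref{eqn:R}.

\emph{Step 4.} We now evaluate \eqref{eqn:vandermonde}, which equals $\pm w$. Up to sign, the $l'$-th factor of $Q$ contributes to $h_{\alpha_l}(\alpha_l)$ the number
\[
\frac{1}{(\alpha_l-\alpha_{l'})!\,(\beta_{l'}-\alpha_l)!}\ \text{ if }\alpha_{l'}\le\alpha_l,\qquad\quad
\frac{(\alpha_{l'}-\alpha_l-1)!}{(\beta_{l'}-\alpha_l)!}\ \text{ if }\alpha_{l'}>\alpha_l.
\]
In the product over $l$ and $l'$, the factorials involving two $\alpha$'s cancel against the Vandermonde factors. Hence
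\[
w=\pm\frac{(c^rr!)^{m+1}}{\prod_{l,l'}(\beta_{l'}-\alpha_l)!}.
\]
The length of $\cT(X_k;A_p)/V_p$ is $-v_p(W)=-v_p(w)$, which is \eqref{eqn:length}.
\end{proof}

\begin{example}
For the Fubini-Study metric we have $N=1$, and one can take $[\alpha_l,\beta_l]=[0,k]$ for all $l$. Then \eqref{eqn:length} equals $m(m+1)v_p(k!)$. This is the sum of the contributions $m(m+1)v_p(d)$ of the $d$-fold iterates for $d\le k$.
\end{example}

\section{Proof of the main theorem}\label{sec:proof}

Multiplying $\Theta$ by a power of $q$, we can assume that $\alpha_0=0$. Then all of the $\alpha_l$ and $\beta_l$ lie in $[0,(m+1)Nk]$. Fix a sequence of values of $k$, tending to infinity, along which
\[
\alpha_l/k\to a_l,\qquad\beta_l/k\to b_l.
\]
The limits satisfy
\begin{equation}\label{eqn:sum}
0=a_0\le\cdots\le a_m\le b_m\le\cdots\le b_0,\qquad\sum_l(b_l-a_l)=(m+1)N.
\end{equation}
Call $t>0$ \emph{generic} if it is regular, and none of the numbers $Nt$ and $(b_{l'}-a_l)t$ is a nonzero integer. This excludes only a discrete set.

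Given a generic $t$, the prime number theorem lets us choose primes $p=p(k)$ with $k/p\to t$. For large $k$, Proposition~\ref{prop:torsion} applies with $s=k+\epsilon$. Also $p$ does not divide $c$, and $p^2>(m+1)r$, so that
\begin{equation}\label{eqn:kappa}
v_p(c^rr!)=\lfloor r/p\rfloor=\lfloor Nt\rfloor.
\end{equation}

\subsection{Counting closed geodesics}

\begin{lemma}\label{lem:count}
For generic $t$ we have
\begin{equation}\label{eqn:E}
E(t)=\sum_{l,l'=0}^m\lfloor(b_{l'}-a_l)t\rfloor-(m+1)\lfloor Nt\rfloor.
\end{equation}
Moreover $a_m<b_m$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:torsion}, $E(t)$ equals \eqref{eqn:length} for large $k$. We also have
\[
v_p\big((\beta_{l'}-\alpha_l)!\big)=\lfloor(\beta_{l'}-\alpha_l)/p\rfloor=\lfloor(b_{l'}-a_l)t\rfloor.
\]
Together with \eqref{eqn:kappa}, this proves \eqref{eqn:E}.

At $t=n$, the left side of \eqref{eqn:E} jumps by $m(m+1)$, by Proposition~\ref{prop:perfect}(c). Since $Nn\in\Z$, the sum on the right side must jump by $(m+1)^2$. So every term of the sum jumps, and no $b_{l'}-a_l$ is zero.
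\end{proof}

To finish, we need to show that the numbers $b_l$ are a permutation of the numbers $a_l+N$. For this we use the lattices themselves.

\subsection{Computation of the lattices}

For $t>0$ and $y\in\R$, define the homogeneous polynomial
\[
Q^t_y(x,u)=\prod_{l=0}^m\ \prod_{\substack{j\in\Z\\ a_lt\le j+y\le b_lt}}(x-ju).
\]
For $g\in\Z[x,u]$, define $[g/Q^t_y]\in V[u^{\pm1}]$ as in \eqref{eqn:bracket}, using the coefficients of $(x-ju)^{-l-1}$ in the partial fraction expansion in $x$. Let $\cG^t_y$ be the $\K[u]$-span of these vectors, and put
\[
\cG(t)=\sum_{y\in\R}\cG^t_y.
\]
Note that $\cG^t_{y+1}=\cG^t_y$, and that $\cG^t_y\subset\cG^{t'}_{y'}$ whenever $Q^t_y$ divides $Q^{t'}_{y'}$. There are only finitely many distinct summands. Since $Q^t_{a_mt}$ is divisible by $x^{m+1}$, the module $\cG(t)$ contains $V[u]$. So $\cG(t)$ is a lattice.

We refer to the images of $a_lt$ and $b_lt$ in $\R/\Z$ as the \emph{left points} and \emph{right points} at time $t$. As $y$ increases, $Q^t_y$ gains a factor at each left point and loses a factor at each right point.

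\begin{proposition}\label{prop:lattice}
For generic $t$ we have $\cL(t)=u^{\lfloor Nt\rfloor}\cG(t)$.
\end{proposition}

\begin{proof}
Take $k$ large and $p=p(k)$. Factor $Q=\prod_{d=0}^{p-1}Q_d$, where $Q_d$ has the roots congruent to $d$ modulo $p$. The $Q_d$ are monic and pairwise coprime modulo $p$, so they are pairwise comaximal in $\Z_{(p)}[\sigma]$. By partial fractions, Proposition~\ref{prop:R}, and \eqref{eqn:kappa}, we have
\begin{equation}\label{eqn:classes}
\cT(X_k;A_p)=p^{\lfloor Nt\rfloor}\sum_{d=0}^{p-1}\operatorname{span}_{A_p}\big\{[g/Q_d]\ \big|\ g\in\Z[\sigma]\big\}.
\end{equation}
Translating $\sigma$ by $d$ multiplies the brackets by a power of $q$, so it does not change the spans. After this translation, $Q_d$ becomes
\[
\prod_{l=0}^m\ \prod_{\substack{j\in\Z\\ \alpha_l/p\le j+d/p\le\beta_l/p}}(\sigma-jp).
\]
This is the formula for $Q^t_y(\sigma,p)$ with $y=d/p$, except that $a_lt$ and $b_lt$ are replaced by the nearby numbers $\alpha_l/p$ and $\beta_l/p$.

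Since $t$ is generic and $a_m<b_m$, no left point equals a right point. Remove from $\R/\Z$ small disjoint open arcs around the distinct left and right points. On each remaining arc, the exact and approximate polynomials are locally constant in $y$, and they agree for large $k$. Each remaining arc contains a point $d/p$. If $y$ lies in a removed arc, then moving $y$ out of it, upward at a left point and downward at a right point, only adds factors to either polynomial. So the remaining arcs generate both $\cG(t)$ and the sum in \eqref{eqn:classes}.

Finally, the substitution $q\mapsto q^p$, $u\mapsto p$ sends $[g(x,u)/Q^t_y(x,u)]$ to $[g(\sigma,p)/Q^t_y(\sigma,p)]$. So \eqref{eqn:classes} says that $\cT(X_k;A_p)=(u^{\lfloor Nt\rfloor}\cG(t))[p]$. By Proposition~\ref{prop:torsion}, this also equals $\cL(t)[p]$. The result follows from Lemma~\ref{lem:special}.
\end{proof}

\subsection{Matching the endpoints}

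\begin{proposition}\label{prop:match}
There is a permutation $\pi$ with $b_{\pi(l)}=a_l+N$ for all $l$.
\end{proposition}

\begin{proof}
Let $t_0=1/N$, and choose generic $t'<t_0<t''$ very close to $t_0$. By \eqref{eqn:monotone} and Proposition~\ref{prop:lattice}, we have
\begin{equation}\label{eqn:inclusion}
\cG(t')\subset u\,\cG(t'').
\end{equation}

Let $\omega$ range over real representatives of the distinct left and right points at time $t_0$. Suppose that $\omega$ occurs $c_\omega$ times as a left point and $c'_\omega$ times as a right point. Fix $\eta>0$ much smaller than the distances between these points. We can assume that $t''-t'$ is much smaller than $\eta$. Define the lattice
\[
\cG'=\cG(t')+\sum_\omega\cG^{t_0}_\omega.
\]
If $y$ is within $\eta$ of some $\omega$, then $Q^{t''}_y$ divides $Q^{t_0}_\omega$. If $y$ is not within $\eta$ of any $\omega$ modulo $\Z$, then $Q^{t''}_y=Q^{t'}_y$. Hence $\cG(t'')\subset\cG'$. By \eqref{eqn:inclusion}, the module $\cG'/\cG(t')$ surjects onto $\cG'/u\cG'\simeq\K^{m+1}$. So it cannot be generated over $\K[u]$ by fewer than $m+1$ elements.

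On the other hand, we have factorizations
\[
Q^{t_0}_\omega=P_\omega\,Q^{t'}_{\omega-\eta}=P'_\omega\,Q^{t'}_{\omega+\eta},
\]
where $P_\omega$ and $P'_\omega$ are monic in $x$, of degrees $c_\omega$ and $c'_\omega$. So $[g/Q^{t_0}_\omega]$ lies in $\cG(t')$ whenever $g$ is divisible by $P_\omega$ or by $P'_\omega$. By division with remainder, the image of $\cG^{t_0}_\omega$ in $\cG'/\cG(t')$ is generated by $\min(c_\omega,c'_\omega)$ elements. Therefore
\[
m+1\le\sum_\omega\min(c_\omega,c'_\omega).
\]
Since $\sum c_\omega=\sum c'_\omega=m+1$, it follows that $c_\omega=c'_\omega$ for all $\omega$.

Thus there is a permutation $\pi$ such that each $(b_{\pi(l)}-a_l)/N$ is an integer. These $m+1$ integers are positive by Lemma~\ref{lem:count}, and their sum is $m+1$ by \eqref{eqn:sum}. So they all equal $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
Put $\xi_l=a_l$. By Proposition~\ref{prop:match}, the differences $b_{l'}-a_l$ consist of $m+1$ copies of $N$ together with the numbers $s_{ij}=N+\xi_i-\xi_j$ for $i\ne j$. They are positive by Lemma~\ref{lem:count}. Equation \eqref{eqn:E} becomes
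\[
E(t)=\sum_{i\neq j}\lfloor s_{ij}t\rfloor.
\]
Taking jumps gives the formula for $\mu(t)$. Since $\mu(1)=m(m+1)$, all of the $s_{ij}$ are integers. The odd cohomology vanishes by Proposition~\ref{prop:perfect}(a). The same proposition, applied to $F_{N,\xi}$, shows that the multiplicities of this Katok metric are the Euler characteristics computed in \S1.1. These agree with $\mu(t)$.
\end{proof}

\section{Torus actions}\label{sec:torus}

\begin{proof}[Proof of Theorem~\ref{thm:torus}.]
We identify elements of the Lie algebra $\mathfrak t$ of $T$ with vector fields on $Y$. Let $b_0\in\mathfrak t$ be the Reeb vector field.

\emph{Step 1.} For $b\in\mathfrak t$ close to $b_0$, the form $\alpha/\alpha(b)$ has Reeb vector field $b$. It is the Liouville form on a hypersurface in $T^*M$ which is $C^2$-close to the unit cosphere bundle, and hence fiberwise strongly convex. So $b$ generates the geodesic flow of a Finsler metric. If $b$ is rational, then this metric is Besse. We denote its multiplicities by $\mu_b$.

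The action of $T$ has no fixed points. On each one-dimensional orbit, $T$ acts through a unique character $w$ whose kernel is the isotropy group and which satisfies $w(b_0)>0$. On this orbit, the flow of $b$ has least period $1/w(b)$. Only finitely many characters occur; call this set $\mathcal W$. Let $\chi_w$ be the compactly supported Euler characteristic of the space of orbits with character $w$.

For rational $b$, the torus acts on the space $Y_t/S^1$ defined by $b$, and the fixed points are the one-dimensional orbits in $Y_t$. A compact orbifold with a torus action has the same Euler characteristic as the fixed point set. So by Proposition~\ref{prop:perfect}(a),
\[
\mu_b(t)=\sum_{w\in\mathcal W,\ w(b)t\in\Z}\chi_w.
\]
This function of $t$ determines the numbers $w(b)$ with their signed multiplicities, starting from the largest. Choose $b$ so that the $w(b)$ are distinct. Then Theorem~\ref{thm:main} shows that $\chi_w\ge0$ and $\sum\chi_w=m(m+1)$. Let $w_1,\ldots,w_{m(m+1)}$ be the list in which $w$ appears $\chi_w$ times.

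\emph{Step 2.} By Theorem~\ref{thm:main}, for every rational $b$ near $b_0$ the vector $(w_e(b))_e$ is a rearrangement of a vector $(N+\xi_i-\xi_j)_{i\ne j}$. So it lies in one of finitely many linear subspaces of dimension at most $m+1$. By density, one of these subspaces contains $(w_e(b))_e$ for all $b\in\mathfrak t$.

We claim that for every $w\in\mathcal W$, some $w_e$ is a positive integer multiple of $w$. For rational $b$ near $b_0$, the number $1/w(b)$ is in the length spectrum, so $w_e(b)/w(b)\in\Z$ for some $e$. These ratios are bounded near $b_0$. Choosing $b$ outside finitely many hyperplanes proves the claim.

\emph{Step 3.} To prove (a), it is enough to show that $b\mapsto(w_e(b))_e$ is injective. Suppose that $b'$ is in the kernel. By the claim, $b'$ vanishes on every one-dimensional orbit. Fix a rational $b$ near $b_0$. The function $\alpha(b')/\alpha(b)$ descends to a component of the moment map on the closed symplectic orbifold $Y/S^1$. It attains its extrema at fixed points \cite{lt}, so it is identically zero. A contact vector field tangent to $\ker\alpha$ vanishes, so $b'=0$.

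To prove (b), replace $T$ by the closure of the geodesic flow. The closed geodesics are then exactly the one-dimensional orbits. By the claim, the length spectrum consists of the multiples of the numbers $1/w_e(b_0)$. By Step 2, the positive numbers $w_e(b_0)$ are the frequencies \eqref{eqn:freq} of a Katok metric.
\end{proof}

\end{document}
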